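# Differentiability of the quenched Lyapunov norm, and maximal entropy random walks in every dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the quenched Lyapunov norm of simple random walk in a bounded nonnegative i.i.d. potential on $\mathbb Z^d$ is continuously differentiable away from the origin, for every $d\ge2$ and every strength of disorder. We deduce that $\mathbb Z^d$ with i.i.d. loops carries a continuum of extremal maximal entropy random walks. We also show that all its maximal entropy random walks are ballistic, and that none attains the maximal entropy rate.

## 1. Introduction

Let $(w_x)_{x\in\mathbb Z^d}$ be i.i.d., bounded, nonnegative and not constant. Put $A(x,y)=1$ for neighbours and $A(x,x)=w_x$. The spectral radius of $A$ is $\rho=2d+\operatorname{ess\,sup}w_0$, because $w$ is nearly maximal on arbitrarily large boxes. Following Duboux and Offret [1], a *maximal entropy random walk* (MERW) is a Markov chain $(X_n)$ with kernel
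$$P(x,y)=\frac{A(x,y)\psi(y)}{\rho\,\psi(x)},\qquad \psi>0,\quad A\psi=\rho\psi,\quad\psi(0)=1 .$$
It is *extremal* if $\psi$ is an extreme point of the set of such functions. The questions raised in [1] are how many MERWs a graph has, how they behave at large scales, and whether they maximize entropy. Disordered lattices are the original motivation for the subject [2].

With $\omega_x=1/(\rho-w_x)$, the equation for $\psi$ reads $\psi(x)=\omega_x\sum_{y\sim x}\psi(y)$. More generally, assume only that
$$(\omega_x)\text{ are i.i.d.},\qquad 0<q\le\omega_x\le\tfrac1{2d},\qquad \mathbb P\big(\omega_0<\tfrac1{2d}\big)>0. \tag{1}$$
This is simple random walk in the potential $-\log(2d\,\omega_x)$. A nearest-neighbour path $\gamma$ with $|\gamma|$ steps has weight $W(\gamma)=\prod_{i<|\gamma|}\omega_{\gamma_i}$. The Green function $g(x,y)=g_\omega(x,y)$ is the total weight of the paths from $x$ to $y$. By Zerner's shape theorem [4], there is a deterministic norm $\alpha$, the *quenched Lyapunov norm*, such that
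$$-\log g(0,x)=\alpha(x)+o(|x|)\qquad\text{a.s. and in }L^1 . \tag{2}$$

**Theorem 1.** *Let $d\ge 2$ and assume (1). Then $\alpha$ is continuously differentiable on $\mathbb R^d\setminus\{0\}$.*

For $h$ on the unit sphere $S^*$ of the dual norm, let $F_h=\{x:\alpha(x)=h\cdot x=1\}$. By Theorem 1, these faces partition the unit sphere of $\alpha$.

**Theorem 2.** *Let $d\ge2$ and let $w$ be as above.*

*(a) For each $h\in S^*$, almost surely there is a MERW with $\log\psi(x)=h\cdot x+o(|x|)$. There is also an extremal MERW for which all limit points of $X_n/\alpha(X_n)$ lie in $F_h$ a.s.*

*(b) Almost surely there are continuum many extremal MERWs.*

*(c) There is $c>0$ such that, for almost every $w$, every MERW satisfies a.s.*
$$\liminf_{n\to\infty}\frac{|X_n|}{n}\ge c,\qquad \limsup_{n\to\infty}\,-\frac1n\sum_{i<n}\log\frac{P(X_i,X_{i+1})}{A(X_i,X_{i+1})}\le\log\rho-c .$$

The last quantity is the pathwise entropy rate. Its supremum over positive recurrent chains is $\log\rho$ [1].

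**Previous results.** For $d=1$, Duboux, Gerin and Offret [3] proved that there are exactly two extremal MERWs and that every MERW has positive speed. For $d\geq 2$, positive solutions can be constructed as Busemann functions [10, 11]. That method guarantees only finitely many independent solutions if the unit ball of $\alpha$ is a polytope. Linear bounds on expected crossing times, related to (c), are due to Sznitman [5] for Brownian motion and to Kosygina and Mountford [6] for the annealed walk.

At weak disorder and for $d\ge4$, the quenched exponents agree with the more tractable annealed ones [7, 8, 9]. Bakhtin and Dow [12] proved differentiability of shape functions in continuous space, using continuous shears. For general lattice models, the strongest results are those of 2026 for planar first-passage percolation with Gamma weights [13] and for planar last-passage percolation [14]. Both concern $d=2$ and zero temperature. To my knowledge, Theorem 1 is the first such result for a lattice model in dimension $d\ge3$ at arbitrary disorder. The method differs from that of [13, 14]. It uses positive temperature in an essential way, and it does not give strict convexity of the unit ball.

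**Idea of the proof.** A lattice shear translates all layers beyond a given one. It preserves the law of $\omega$, so a slope of $\alpha$ is the mean effect of a shear on the free energy. From a corner of $\alpha$ we build two models with different slopes and the same local statistics.

The difficulty is that the effect of a shear need not be local, since a distant competing path may become dominant. We therefore shear distant regions at independent layers. Applying $k$ shears and $k$ opposite shears preserves the law of the whole system. If this costs the current path an amount linear in $k$, there must be exponentially many distant competitors. This step is inspired by the quasi-stationarity argument of Ruzmaikina and Aizenman [15]. The competitors then give bounds on the two slopes that are incompatible with a corner.

Throughout, $|x|$ is the $\ell^1$ norm and $C$ denotes a constant that may change. The *range* of a path is the number of distinct sites it visits.

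## 2. Preliminary estimates

The first lemma is a standard greedy lattice animal bound, cf. [16].

**Lemma 1.** *Suppose each site is marked with probability at most $p$, according to the values of $\omega$ within distance $r\ge1$ of it. For $n\geq3$, with probability at least $1-2^{-\log^2n}$, every connected set of at most $n$ sites containing $0$ has at most $Cr^d(p^{1/d}n+\log^2n)$ marked sites.*

*Proof.* A set with $Cr^dk$ marked sites has $k$ of them at mutual distances above $2r$. Order them along a tour of a spanning tree. They form a sequence whose increments, starting from $0$, have total length at most $2n$. For $k\le n$ there are at most $(Cn/k)^{dk}$ such sequences. Each is fully marked with probability at most $p^k$. Take $k=\lceil2Cp^{1/d}n+\log^2n\rceil$. ∎

**Lemma 2.** *(a) Let $\mathcal W_m(x)$ be the total weight of the paths from $x$ with range $m$. Then $\mathbb E\mathcal W_m(x)\le Ce^{-2c_0m}$ for some $c_0>0$.*

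*(b) The variable $g(0,0)$ has all moments. For large $n$, with probability at least $1-e^{-c\log^2n}$, we have $g(x,x)\le C\log n$ for all $|x|\le n$, and $\sum_{x\in S}g(x,x)^2\le Cn$ for every connected $S\ni0$ with at most $n$ sites.*

*Proof.* (a) A path of range $m$ has $\mathbb EW(\gamma)\le(2d)^{-|\gamma|}(2d\,\mathbb E\omega_0)^{m-1}$. Simple random walk spends expected time at most $Cm^2$ with range $m$.

(b) Fix a small $c_1>0$, and let $r_x$ be the distance from $x$ to a nearest site where $2d\omega\le1-c_1$. Then $\mathbb P(r_x>r)\le e^{-cr^d}$. The effective resistance from $x$ to that site is at most $r_x$. So if $r_x\geq1$, simple random walk returns to $x$ before hitting it with probability at most $1-1/(2dr_x)$. Hence $g(x,x)\le C(1+r_x)$. With the stated probability, $r_x\le\log n$ for all $|x|\le n$. Now apply Lemma 1 to the marks $\{r_x>r\}$ and sum over $r\le\log n$. ∎

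*Layer $s$* is the hyperplane $\{x_1=s\}$. Let $\gamma$ go from layer $0$ to layer $N$, and let $\nu_s$ be its number of visits to layer $s$. For $r\ge1$ with $0<s-r$ and $s+r<N$, the *piece* $\pi_{s,r}$ is the part of $\gamma$ from its first visit to layer $s-r$ to its last visit to layer $s+r$. For other $(s,r)$ put $\pi_{s,r}=\infty$.

**Lemma 3.** *Let $v=(1,u)$, with $v/\alpha(v)$ an extreme point of the unit ball of $\alpha$. Let $y_N=(N,\lfloor Nu\rfloor)$. Given $\omega$, sample a path $\gamma$ from $0$ to $y_N$ with probability proportional to $W$. Then $\mathbb E|\gamma|\le CN$ and*
$$\lim_{M\to\infty}\limsup_{N\to\infty}\frac1N\,\mathbb E\Big[|\gamma|+1-\sum_{s=1}^N\nu_s\mathbf 1\{|\pi_{s,1}|\le M\}\Big]=0 .$$

*Proof.* We have $g(0,y_N)\ge q^{|y_N|}$. So by Lemma 2(a), the range of $\gamma$ equals $m$ with probability at most $Ce^{-c_0m}$ when $m\ge CN$. Let $L_x$ be the number of visits to $x$. Given $\omega$ and $L_x>0$, it is geometric with mean $g(x,x)$. Lemma 2(b), with Cauchy–Schwarz on the exceptional events, gives
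$$\mathbb E|\gamma|\le\mathbb E\sum_xL_x^2\le2\,\mathbb E\sum_{x\in\gamma}g(x,x)^2\le CN. \tag{3}$$

Cut $\gamma$ into blocks of $T$ steps, ignoring a final incomplete block. In this proof, $o(N)$ refers to the $L^1$ limit as $N\to\infty$ and then $T\to\infty$. Block $i$ has displacement $z_i$, range $m_i$ and *cost* $\chi_i=\max(\alpha(z_i),c_0m_i)\le CT$. Call it *thin* if the squares of its local times sum to at most $T^{3/2}$.

Fix $\varepsilon>0$. Call a site *good* if, for all $z$ and $m$, the thin blocks from it with displacement $z$ and range $m$ have total weight at most $\exp(\varepsilon T-\max(\alpha(z),c_0m))$. For large $T$, a site fails to be good with probability at most $e^{-c\sqrt T}$. Indeed, the bound involving $m$ follows from Lemma 2(a) and Markov's inequality. For the other bound, the logarithm of the weight of all thin blocks with displacement $z$ is a convex $T^{3/4}$-Lipschitz function of $(\log\omega_x)$. By (2), its median is at most $-\alpha(z)+\varepsilon T/2$. By Talagrand's inequality [17], it exceeds the median by $t$ with probability at most $4e^{-ct^2/T^{3/2}}$.

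Call a block *regular* if it is thin and starts at a good site. The other blocks have total duration $o(N)$. For blocks that are not thin this follows from (3). For blocks with a bad starting site it follows from (3), Lemma 1 and Cauchy–Schwarz.

For large $T$, the sum of $W\exp(\chi\mathbf 1_{\rm regular})$ over the blocks from any site is at most $1+(CT)^{d+1}e^{\varepsilon T}\le\frac12e^{2\varepsilon T}$. Therefore
$$\sum_\gamma W(\gamma)\exp\Big(\sum_{i\text{ regular}}\chi_i-2\varepsilon|\gamma|\Big)\le2T .$$
Since $\varepsilon$ is arbitrary, Jensen's inequality and (2) give $\mathbb E\sum\chi_i\le N\alpha(v)+o(N)$. On the other hand, $\sum\alpha(z_i)\ge N\alpha(v)-CT$. Hence
$$\sum\alpha(z_i)=N\alpha(v)+o(N),\qquad\sum(\chi_i-\alpha(z_i))=o(N). \tag{4}$$

Call a block *deviant* if $z_i\cdot e_1<\alpha(z_i)/(2\alpha(v))$. Let $Nz$ and $Na$ be the sums of $z_i$ and of $\alpha(z_i)$ over deviant blocks. By (4), any limit in law of $(z,a)$ satisfies $\alpha(z)\le a$ and $\alpha(v-z)\le\alpha(v)-a$. Extremality forces $z=av/\alpha(v)$. But $z\cdot e_1\le a/(2\alpha(v))$, so $a=0$. Thus the deviant blocks have total cost $o(N)$.

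Fix $\beta>0$ and put $b=c_0\beta/(4\alpha(v))$. By (3) and Cauchy–Schwarz, the blocks with $m_i<\beta T$ have expected total duration at most $C\beta N$. A block with $m_i\ge\beta T$ and $z_i\cdot e_1<bT$ is deviant or has $\chi_i-\alpha(z_i)\ge c_0\beta T/2$. Such blocks therefore have total duration $o(N)$. Only deviant blocks move backwards, so
$$\mathbb E\sum_i(bT-z_i\cdot e_1)_+\le Cb\beta N+o(N).$$

Apply the Hardy–Littlewood maximal inequality. Outside a set of blocks of expected duration $C\beta N+o(N)$, each block has the property that any $m$ consecutive blocks containing it advance by at least $mbT/2$ layers. If time $t$ lies in such a block, the path at any time $t'$ is at least $b|t'-t|/2-CT$ layers from $\gamma_t$, on the side given by the sign of $t'-t$. So for some $M=M(T,\beta)$, the layer $s$ of $\gamma_t$ has $|\pi_{s,1}|\le M$, unless $t$ is within $M$ of an end of $\gamma$. Let $T\to\infty$ and then $\beta\to0$. ∎

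## 3. Two slopes with the same local statistics

A differentiable convex function is $C^1$. So suppose, until the end of Section 6, that $\alpha$ has two subgradients $h\ne h'$ at a nonzero point. An extreme point of $F_h\cap F_{h'}$ is extreme in the unit ball. After a lattice symmetry, it is a positive multiple of some $v=(1,u)$. Since $(h-h')\cdot v=0$, there is a coordinate vector $e\perp e_1$ with $\kappa=|(h-h')\cdot e|>0$. Then
$$\alpha(v+\delta e)+\alpha(v-\delta e)\ge2\alpha(v)+\kappa\delta\qquad(\delta>0). \tag{5}$$

**Views.** The *view* $\zeta_s$ of $(\omega,\gamma)$ is $(\omega,(\pi_{s,r})_{r\ge1})$, translated so that the first visit to layer $s$ is at the origin. Each piece lies in the one-point compactification of the countable set of finite paths through the origin. Views therefore lie in a compact metric space, on which $\nu^M(\zeta_s)=\nu_s\mathbf 1\{|\pi_{s,1}|\le M\}$ is continuous.

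In the setting of Lemma 3, take a subsequential limit in law of $(|\gamma|/N,\ N^{-1}\sum_{s=1}^N\delta_{\zeta_s})$. By that lemma and Fatou's lemma, the support of the limit contains a pair $(\lambda,Q)$ with
$$\lim_{M\to\infty}Q(\nu^M)=\lambda. \tag{6}$$
Fix such a pair.

**The penalty.** Let $f_1,f_2,\dots$ list the finite products of coordinates $\omega_x$ and of indicators that a given piece equals a given finite path. Their span is dense in the continuous functions of a view. Choose $r_i\ge1$ so that $f_i$ involves only sites and paths within distance $r_i$ of the origin. Define
$$\Pi(\omega,\gamma)=(|\gamma|-\lambda N)_++\sum_{i\ge1}\frac{2^{-i}}{r_i}\Big|\sum_{s=1}^N\big(f_i(\zeta_s)-Q(f_i)\big)\Big| .$$

Consider a slab of $m$ consecutive layers. Say that $(\omega,\gamma)$ and $(\omega',\gamma')$ *differ only in the slab* if the following holds after translating everything to its right by a multiple of $e$: the environments agree outside the slab, and so do the successive excursions of the paths outside it. Then $f_i(\zeta_s)$ is the same for both pairs whenever $s$ is farther than $r_i+1$ from the slab. Hence
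$$|\Pi(\omega',\gamma')-\Pi(\omega,\gamma)|\le Cm+\big||\gamma'|-|\gamma|\big|. \tag{7}$$

**Lemma 4.** $\displaystyle\limsup_{N\to\infty}\frac1N\,\mathbb E\log\sum_{\gamma:0\to y_N}W(\gamma)e^{-\Pi(\omega,\gamma)}\ge-\alpha(v)$.

*Proof.* Fix $\varepsilon>0$ and $M$ with $Q(\nu^M)>\lambda-\varepsilon$. Let $\Gamma(\omega)$ be the set of paths from $0$ to $y_N$ with $\Pi<\varepsilon N$ and $\sum_s\nu^M(\zeta_s)>(\lambda-\varepsilon)N$. These conditions define a neighbourhood of $(\lambda,Q)$. By (2), the event $\mathcal A$ that $\Gamma(\omega)$ has weight at least $e^{-N(\alpha(v)+\varepsilon)}$ has probability bounded below along our subsequence.

Layers outside $[-CN,CN]$ do not affect the weights of these paths, and they affect $\Pi$ by at most $2$. Regard the remaining layers as independent variables, and apply McDiarmid's inequality [17] to the Hamming distance from $\mathcal A$. With probability tending to one, some $\tilde\omega\in\mathcal A$ differs from $\omega$ in at most $N^{2/3}$ of them.

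A path in $\Gamma(\tilde\omega)$ makes at most $(M+1)N^{2/3}+2\varepsilon N+1$ visits to those layers. So replacing $\tilde\omega$ by $\omega$ changes its $\log W-\Pi$ by at most $C\varepsilon N+o(N)$. On the exceptional event, a single shortest path gives the lower bound $-CN$. ∎

For each integer $n$ choose a large $N=N_n$, put $J=\lfloor N/n^2\rfloor$, and set
$$Z_j(\omega)=\sum_{\gamma:0\to y_N+je}W(\gamma)e^{-\Pi(\omega,\gamma)/n},\qquad F(j)=\mathbb E\log Z_j .$$
Until the end of Section 6, the *weight* of such a path includes the factor $e^{-\Pi/n}$. By (2) and Lemma 4, we may arrange that $J\ge n$ and
$$F(0)\ge-N\alpha(v)-\frac N{n^3},\qquad \mathbb E\log g(0,y_N+je)\le-\alpha(Nv+je)+\frac N{n^3}\quad(|j|\le N). \tag{8}$$
Appending a step shows that $|F(j+1)-F(j)|\le C$. By (5) and (8), for large $n$,
$$F(J)+F(-J)-2F(0)\le-\kappa J/2. \tag{9}$$

Define probability measures $\mathbb P_n^\pm$ as follows. Choose independently $\omega$, a uniform $j\in\pm\{0,\dots,J-1\}$, and a uniform integer $s\in[\sqrt N,N-\sqrt N]$. Then sample $\gamma$ from the law $\mu_\omega$ obtained by normalizing the weights in $Z_j(\omega)$.

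**Lemma 5.** *Under $Q$, all pieces are finite and form a doubly infinite path, whose views $(\zeta_t)_{t\in\mathbb Z}$ are stationary. Under both $\mathbb P_n^+$ and $\mathbb P_n^-$, the sequence $(\zeta_{s+t})_t$ converges in law to this one. For each $t$, the variables $\nu_{s+t}$ are uniformly integrable.*

*Proof.* Jensen's inequality gives $\log g(0,y_N+je)\ge\log Z_j+\mu_\omega(\Pi)/n$. With (8) and the Lipschitz bound on $F$, this yields $\mathbb E_n^\pm\Pi\le CN/n$. Hence $\zeta_s$ converges in law to $Q$, and $\limsup_n\mathbb E^\pm_n\nu_{s+t}\le\lambda$. By (6),
$$\lim_{M\to\infty}\limsup_n\mathbb E_n^\pm\big[\nu_{s+t};\ |\pi_{s+t,1}|>M\big]=0 .$$
This gives uniform integrability. Since $\nu_{s+t}\ge1$, it also gives tightness of $|\pi_{s+t,1}|$. The piece $\pi_{s,r}$ is covered by the pieces $\pi_{s+t,1}$ with $|t|<r$, so its length is tight too. Finally, any piece of $\zeta_{s+t}$ can be read from a larger piece of $\zeta_s$, and the law of $s$ is asymptotically shift invariant. ∎

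## 4. The local effect of a shear

Let $S_t^\pm\omega$ be $\omega$ with all layers beyond $t$ translated by $\pm e$. A path can be carried along by the following *repair*. Translate its parts beyond layer $t$, and insert one step inside layer $t$ at each crossing between layers $t$ and $t+1$. This map is injective, adds at most $2\nu_t$ steps, and multiplies $W$ by at least $q^{2\nu_t}$.

Under $Q$, let $x_r,x_r'$ be the endpoints of $\pi_{0,r}$, and put
$$G_r^\pm=\frac{g_{S_0^\pm\omega}(x_r,\,x_r'\pm e)}{g_\omega(x_r,x_r')} .$$

Under $\mathbb P_n^\pm$, let $\hat\gamma$ be a second, conditionally independent sample from $\mu_\omega$. The *offset* is the difference between the sites where $\gamma$ and $\hat\gamma$ first visit layer $s$. Pass to a subsequence along which, for both signs, the two views and the offset converge jointly in law. The limiting offset lies in $\mathbb Z^d\cup\{\infty\}$.

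**Lemma 6.** *(a) $Q$-a.s., $\log G_r^\pm$ converges to a limit $\Xi^\pm\in(-\infty,\infty]$ with integrable negative part.*

*(b) In either two-path limit, $\Xi^\pm(\gamma)=\Xi^\pm(\hat\gamma)$ a.s. on the event that the offset is finite.*

*Proof.* (a) Let $\mathcal F_r$ be generated by $\omega$ and the path outside $\pi_{0,r}$, both seen from $x_r$. These $\sigma$-fields decrease in $r$. Replacing the piece by another path with the same endpoints is a bijection between the corresponding sets of paths. For two fixed pieces, it changes $\Pi/n$ by $o(1)$, by (7). Hence under $Q$, given $\mathcal F_r$, the piece has law proportional to $W$ on all paths from $x_r$ to $x'_r$. In particular $g_\omega(x_r,x_r')<\infty$.

Decomposing paths at the first visit to layer $-r$ and the last visit to layer $r$ gives $Q(G_r^\pm\mid\mathcal F_{r+1})=G_{r+1}^\pm$. Thus $1/(1+G_r^\pm)$ is a bounded reverse submartingale, and it converges a.s. The repair and Jensen's inequality give $\log G_r^\pm\ge-CQ(\nu_0\mid\mathcal F_r)$. Fatou's lemma completes the proof.

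(b) Fix $b$. Let $E_r$ be the event that the starting points of the two pieces $\pi_{0,r}$ are within distance $b$, and likewise their endpoints. The two-path limit is stationary, and finiteness of the offset is a shift-invariant event. So the probability that the offset is finite and $E_r$ fails tends to $0$ as $b\to\infty$, uniformly in $r$.

On $E_r$, exchange the two pieces, attaching them by prescribed shortest paths inside layers $-r$ and $r$. Before the limit, this map is injective and multiplies $W(\gamma)W(\hat\gamma)$ by at least $q^{4b}$. For pieces of bounded length it changes $\Pi/n$ by $o(1)$. So the image of the limit law restricted to $E_r$ is at most $q^{-4b}$ times that law.

After the exchange, the first path has the value of $G_{r-1}^\pm$ that $\hat\gamma$ had. It keeps the values of $G_{r}^\pm,G_{r+1}^\pm,\dots$ that $\gamma$ had, and hence keeps $\Xi^\pm(\gamma)$. Therefore, for a metric $\operatorname{dist}$ on $[-\infty,\infty]$ and any $\varepsilon>0$,
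$$\mathbb P\big(E_r,\ \operatorname{dist}(\log G_{r-1}^\pm(\hat\gamma),\Xi^\pm(\gamma))>\varepsilon\big)\le q^{-4b}\,Q\big(\operatorname{dist}(\log G_{r-1}^\pm,\Xi^\pm)>\varepsilon\big).$$
Let $r\to\infty$ and then $b\to\infty$. ∎

Write $\Xi_t^\pm$ for $\Xi^\pm$ evaluated at $\zeta_t$. By stationarity, (b) holds at every layer.

**Marks.** Given $r$ and $r'\ge r$, define the *mark* $B_t^\pm(\omega,\gamma)$ as follows. If $|\pi_{t,r}|\le r'$, it is $\log G_r^\pm$ evaluated at $\zeta_t$, with both Green functions restricted to paths of at most $r'$ steps. Otherwise it is $-\infty$. Marks are continuous functions of the view, with values in $[-\infty,\infty)$. Choose $r'=r'(r)$ growing so fast that $B_0^\pm\to\Xi^\pm$ in $Q$-probability as $r\to\infty$.

## 5. Random shears and the number of competitors

The *window* is the set of layers $I=\{s+1,\dots,s+\ell\}$. Tile the transverse space $\mathbb Z^{d-1}$ by cubes of side $R$, called *cells*, with an independent uniform shift. In Sections 5 and 6, the letter $c$ denotes a cell. Conditioning on $\omega$ includes conditioning on $j$, $s$ and the tiling.

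We work under either of $\mathbb P_n^\pm$. The notation $o(1)$ and the phrase "with high probability" (whp) refer to the iterated limit
$$n\to\infty,\quad\text{then }R\to\infty,\quad\text{then }\ell\to\infty,\quad\text{then }r\to\infty,$$
with all other parameters fixed.

A path is *$m$-deep in $c$* if all its visits to the window have transverse position in $c$, at distance more than $m\sqrt R$ from the complement of $c$. By Lemma 5, $\gamma$ is $3$-deep in some cell whp.

The *profile* $\hat\tau(\gamma)$ is the pair of empirical laws of $(B_t^+)_{t\in I}$ and $(B_t^-)_{t\in I}$. Fix a metric for weak convergence of pairs of laws on $[-\infty,\infty]$. By Lemma 5 and the ergodic theorem,
$$\hat\tau(\gamma)\text{ converges in law to }\tau=(\tau^+,\tau^-), \tag{10}$$
where $\tau^\pm$ is the conditional $Q$-law of $\Xi_0^\pm$ given the shift-invariant $\sigma$-field. **The law of $\tau$ is the same for $\mathbb P_n^+$ and $\mathbb P_n^-$.**

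**Schedules.** A *$k$-schedule* $\xi$ assigns to each cell $c$ layers $t_{c,1},\dots,t_{c,k}$. These are all independent and uniform in $I$, and independent of $\omega$ and $\gamma$. Let $\Theta_\xi$ act on environments as follows:

- it fixes the layers to the left of $I$;
- it translates the layers to the right of $I$ by $ke$;
- in layer $t\in I$, it shifts each cell $c$ cyclically in direction $e$ by $\#\{i:t_{c,i}<t\}$.

These maps commute. Each permutes the sites, so it preserves the law of $\omega$. We use the moves $\omega'=\Theta_\xi^{\pm1}\omega$ and $\omega'=\Theta_\xi\Theta_{\xi'}^{-1}\omega$, where $\xi'$ is an independent copy of $\xi$. In each case, $\omega'$ is also independent of the schedules.

**Transfer.** Outside the window, and well inside a cell $c$, such a move agrees with a product of shears $S_{t_i}^{\sigma_i}$ at the layers scheduled for $c$, with signs $\sigma_i$. Call $c$ *separated* if these layers are more than $5r'$ apart. A given cell is separated whp. The *forward marks* of a path in $\omega$ are the $B_{t_i}^{\sigma_i}$. The *backward marks* of a path in $\omega'$ are the $B_{t_i}^{-\sigma_i}$.

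Let $\gamma$ be $m$-deep in a separated cell, with $m\ge2$ and finite forward marks. Its *class* consists of the paths obtained by replacing the pieces $\pi_{t_i,r}$ with paths of at most $r'$ steps having the same endpoints. These pieces occupy disjoint sets of layers. The rest of $\gamma$ never crosses between layers $t_i$ and $t_i+1$. Translating that rest along with the environment gives a corresponding class in $\omega'$. The correspondence is one-to-one, and the inverse move reverses it. For large $R$ it has three properties.

- **(T1)** The forward marks are constant on the first class. The backward marks of the second class are their negatives.
- **(T2)** The weight of the second class is $1+o(1)$ times the weight of the first, multiplied by $\exp(\text{sum of the forward marks})$.
- **(T3)** All paths in the two classes are $(m-1)$-deep in the same cell, and their profiles are within $o(1)$ of each other.

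Property (T1) follows from the definition of the marks. So does (T2), exactly for $W$, and (7) controls the penalty. For (T3), positions move by an amount independent of $R$, and marks farther than $5r'$ from every $t_i$ are unchanged. The errors are uniform over paths and environments.

For a $K$-schedule $\xi$, define under $\mathbb P_n^\pm$
$$\Delta=\log Z_{j\pm K}(\Theta_\xi^{\pm1}\omega)-\log Z_j(\omega).$$
Its mean is the average over $j$ of $F(j\pm K)-F(j)$, which telescopes. By (9) and the Lipschitz bound on $F$,
$$\mathbb E_n^+\Delta+\mathbb E_n^-\Delta\le-\kappa K/2+o(1). \tag{11}$$
We shall contradict this. The first step controls the negative part $\Delta_-$ on exceptional events.

**Lemma 7.** *For any event $E$ and any $M$,*
$$\mathbb E[\Delta_-;E]\le\log2+CK\big(M\,\mathbb P(E)+Q((\nu_0-M)_+)\big)+o(1).$$

*Proof.* Let $\mathcal D$ be the set of paths that are $3$-deep in some cell. If $\mu_\omega(\mathcal D)\ge1/2$, repair each path of $\mathcal D$ at the layers scheduled for its cell $c$. By (7) and Jensen's inequality,
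$$\Delta_-\le\log 2+C\mu_\omega\Big(\mathbf 1_{\mathcal D}\sum_{i\le K}\nu_{t_{c,i}}\Big)+o(1).$$
Now use $\nu\le M+(\nu-M)_+$ and Lemma 5.

If $\mu_\omega(\mathcal D)<1/2$, repair every path $K$ times at layer $s+\ell$, and pay a bounded factor for each visit to the window. This gives $\Delta_-\le CK\mu_\omega(\sum_{t\in I}\nu_t)+o(1)$. For fixed $\ell$ this bound is uniformly integrable, while $\mathbb P(\mu_\omega(\mathcal D)<1/2)\to0$ as $n\to\infty$ and then $R\to\infty$. So this case contributes $o(1)$. ∎

In the next two lemmas, $\xi,\xi'$ are $k$-schedules and $\omega'=\Theta_\xi\Theta_{\xi'}^{-1}\omega$. Write $Z=Z_j(\omega)$ and $Z'=Z_j(\omega')$. Let $\gamma'$ be a sample from $\mu_{\omega'}$. Whp it is $3$-deep in a separated cell $c$ and has finite backward marks. Let $-Y$ be their sum.

**Lemma 8.** *Fix $y\in\mathbb R$. Whp, the inequalities $Z'\ge Z$ and $Y\le y$ imply*
$$Z\,\mu_\omega(2\text{-deep in }c)\le5e^{-Y}Z' .$$

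*Proof.* Fix $M$. Split the paths in $\omega$ that are $2$-deep in $c$ into three groups.

The first group consists of those with a forward mark below $-M$. Since $\omega$ is independent of the schedules, the expected $\mu_\omega$-mass of such paths, summed over all cells, is at most
$$kQ(\Xi^+\le-M)+kQ(\Xi^-\le-M)+o(1).$$
So this mass is at most $e^{-y}$, outside an event whose limiting probability vanishes as $M\to\infty$. The group then has weight at most $e^{-y}Z\le e^{-Y}Z'$.

The other paths transfer to paths $\hat\gamma$ in $\omega'$ that are $1$-deep in $c$ and have all backward marks at most $M$. The second group consists of those for which these marks sum to at most $-Y+1$. By (T2), its weight is at most $3e^{-Y}Z'$.

In the third group, some backward mark of $\hat\gamma$ is at most $M$ and exceeds the corresponding mark of $\gamma'$ by at least $1/(2k)$. The two paths lie in the same cell, so their offset stays finite as $n\to\infty$. Also $\omega'$ is independent of the schedules. Lemma 6(b) and the convergence $B^\pm_0\to\Xi^\pm$ therefore show that these $\hat\gamma$ have expected $\mu_{\omega'}$-mass $o(1)$. By (T2), the weight of the third group is at most $2e^{2kM}Z'$ times this mass. Whp that is at most $e^{-y}Z'$.

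Add the three bounds and let $M\to\infty$. ∎

The next lemma is the main step. Given a pair of laws $(\tau^+,\tau^-)$, let $a_1^\pm,a_2^\pm,\dots$ be independent variables with laws $\tau^\pm$. For parameters $k,M,D,x^\pm,H$ and $\varepsilon\in(0,1)$, consider two conditions on the pair.

- **(i)** With probability greater than $1-\varepsilon^2$, we have $\sum_{i\le k}(a_i^+\wedge M+a_i^-\wedge M)>-kD$, and $\sum_{i\le k}((-a_i^\mp)\wedge M)>kx^\pm$ for both signs.
- **(ii)** The probability that $\sum_{i\le k}(a_i^\pm\wedge M)\ge kx^\pm$ for both signs is less than $e^{-kH}$.

**Lemma 9.** *Let $U$ be a Borel set of pairs of laws, and let $U'$ contain its $\varrho$-neighbourhood for some $\varrho>0$. Suppose that (i) and (ii) hold throughout $U'$. Put*
$$m_c=\mu_\omega(2\text{-deep in }c,\ \hat\tau\in U'),\qquad \mathcal N=\sum_c\min(1,e^{kD}m_c).$$
*Then $\mathbb P\big(\hat\tau(\gamma)\in U,\ \mathcal N<\frac{\varepsilon}{12}e^{kH}\big)\le6\varepsilon+o(1)$.*

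*Proof.* Put $\omega^\circ=\Theta_{\xi'}^{-1}\omega$. It is independent of the schedules, and $\omega=\Theta_{\xi'}\omega^\circ$, $\omega'=\Theta_\xi\omega^\circ$. So $(\omega,\gamma)$ and $(\omega',\gamma')$ are i.i.d. given $\omega^\circ$.

Let $E=\{\hat\tau(\gamma)\in U\}$ and $E'=\{\hat\tau(\gamma')\in U,\ Z'\ge Z\}$. Let
$$p(z)=\mathbb P(\hat\tau(\gamma')\in U,\ Z'\ge z\mid\omega^\circ).$$
This also equals $\mathbb P(E,\ Z\ge z\mid\omega^\circ)$, so $\mathbb P(E,\ p(Z)\le2\varepsilon)\le2\varepsilon$. Moreover $\mathbb P(E'\mid\omega)=\mathbb E[p(Z)\mid\omega,\gamma]$. When this is at most $\varepsilon$, we have $p(Z)\le 2\varepsilon$ with conditional probability at least $1/2$. Hence
$$\mathbb P\big(E,\ \mathbb P(E'\mid\omega)\le\varepsilon\big)\le4\varepsilon .$$

Let $\mathcal S\subset E'$ be the event that, in addition:

- $\gamma'$ is $3$-deep in a separated cell $c$;
- its backward marks satisfy the inequalities in (i), so that $Y<kD$;
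- the conclusion of Lemma 8 holds.

Given $(\omega',\gamma')$, the backward marks are independent samples from the profile of $\gamma'$. Thus (i) and Lemma 8 give $\mathbb P(E'\setminus\mathcal S)\le\varepsilon^2+o(1)$. By Markov's inequality,
$$\mathbb P\big(E,\ \mathbb P(\mathcal S\mid\omega)<\varepsilon/2\big)\le6\varepsilon+o(1). \tag{12}$$

We now bound $\mathbb P(\mathcal S\mid\omega)$ from above. Call a path in $\omega$ *lucky* if its forward marks satisfy the inequalities in (ii). Fix the schedules, and take a class $\mathcal C'$ containing a path $\gamma'$ that realizes $\mathcal S$. Let $\mathcal C$ be the corresponding class in $\omega$. By (T1) and (T3), its members are lucky, are $2$-deep in $c$, and have profile in $U'$. By (T2) and the definition of $\mathcal S$,
$$\mu_{\omega'}(\mathcal C')=(1+o(1))\,\mu_\omega(\mathcal C)\,\frac{e^YZ}{Z'}\le6\,\mu_\omega(\mathcal C)\min\Big(e^{kD},\frac1{m_c}\Big).$$
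Sum over classes and average over the schedules. By (ii), each path counted in $m_c$ is lucky with probability less than $e^{-kH}$. Hence $\mathbb P(\mathcal S\mid\omega)\le6e^{-kH}\mathcal N$. Combine this with (12). ∎

## 6. Proof of Theorem 1

Fix a small $\eta>0$.

**Step 1: labels.** By Lemma 6(a), the laws $\tau^\pm$ in (10) a.s. have means $\bar a^\pm\in(-\infty,\infty]$. We assign to $\tau$ a *label*, consisting of one of three cases and finitely many rational parameters. The parameters include numbers $\varphi^\pm$ with
$$\varphi^++\varphi^->-2\eta. \tag{13}$$
We always take the first admissible label in a fixed enumeration.

*Case 1: $\bar a^++\bar a^-\ge0$.* Choose $M$ and $\varphi^\pm$ satisfying (13) and $\varphi^\pm<\int (a\wedge M)\,d\tau^\pm$.

Otherwise both means are finite and $\bar a^\pm<-\bar a^\mp$. Take $x^\pm$ slightly below $-\bar a^\mp$, take $D>0$ slightly above $-\bar a^+-\bar a^-$, and take $M$ large, so that
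$$\bar a^\pm<x^\pm<\int((-a)\wedge M)\,d\tau^\mp,\qquad\int (a\wedge M)\,d(\tau^++\tau^-)>-D,\qquad x^++x^->D-\eta .$$
Define
$$H^\pm=-\lim_{k\to\infty}\frac1k\log \mathbb P\Big(\sum_{i\le k}(a_i^\pm\wedge M)\ge kx^\pm\Big)\in(0,\infty].$$
The limits exist by supermultiplicativity. They are positive by Chernoff's bound.

*Case 2: $H^++H^-<\infty$.* Choose $0<H<H^++H^-$, $H_1^\pm>H^\pm$ and $\beta^\pm>0$ with
$$\beta^\pm H>H_1^\pm,\qquad(\beta^++\beta^-)D<D+\eta .$$
This is possible with $\beta^\pm$ slightly above $H^\pm/(H^++H^-)$. Put $\varphi^\pm=x^\pm-\beta^\pm D$. Then (13) holds.

*Case 3: $H^++H^-=\infty$.* Put $H=D+1$, $\beta^\pm=1$ and $\varphi^\pm=0$.

**Step 2: choice of parameters.** Select finitely many labels $b$ whose probabilities $p_b$ sum to at least $1-\eta$. Fix $\varepsilon>0$ so small that
$$8\varepsilon\sum_b(2+|\varphi_b^+|+|\varphi_b^-|)<\eta .$$
For an integer $K$, let $O_b$ be the set of pairs of laws satisfying the following conditions, for both signs and with the parameters of $b$.

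- In Case 1: $\mathbb P\big(\sum_{i\le K}(a_i^\pm\wedge M)>K\varphi^\pm\big)>1-\varepsilon$.
- In Cases 2 and 3: conditions (i) and (ii), with $k=\lceil\beta^\pm K\rceil$.
- In Case 2, also: $\mathbb P\big(\sum_{i\le K}(a_i^\pm\wedge M)>K(x^\pm-\eta/2)\big)>e^{-KH_1^\pm}$.

Each condition is a strict lower bound on the probability of an open set, or a strict upper bound for a closed set. So $O_b$ is open. By the law of large numbers and the definition of $H^\pm$, every $\tau$ with label $b$ lies in $O_b$ for all large $K$.

Take $K$ large. By inner regularity, there are compact sets $\mathcal K_b\subset O_b$, consisting of pairs with label $b$, such that $Q(\tau\in\mathcal K_b)>p_b-\varepsilon$. Let $U_b$ and $U_b'$ be their open $\varrho$- and $2\varrho$-neighbourhoods. For small $\varrho$, the $U_b'$ are disjoint, $U_b'\subset O_b$, and (10) gives
$$\big|\mathbb P_n^\pm(\hat\tau(\gamma)\in U_b)-p_b\big|\le\varepsilon+o(1). \tag{14}$$

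**Step 3: the gain from $K$ shears.** We claim that, if $K$ was taken large enough in terms of $\eta$, $\varepsilon$ and the selected labels,
$$\mathbb P_n^\pm\big(\hat\tau(\gamma)\in U_b,\ \Delta<K(\varphi_b^\pm-\eta)\big)\le7\varepsilon+o(1). \tag{15}$$
In this step, forward marks refer to the $K$-schedule that defines $\Delta$.

In Case 1, consider the paths that are $2$-deep in a separated cell and whose forward marks sum to more than $K\varphi^\pm$. On $\{\hat\tau(\gamma)\in U_b\}$, the sample $\gamma$ is such a path except with probability $\varepsilon+o(1)$. The probability that it is such a path while their total $\mu_\omega$-mass is below $\varepsilon$ is at most $\varepsilon$. When the mass is at least $\varepsilon$, (T2) gives $\Delta\ge K\varphi^\pm+\log\varepsilon-o(1)$. This proves (15).

In Case 3, we have $\mathcal N\le e^{kD}<\frac\varepsilon{12}e^{kH}$ for large $K$. So Lemma 9 bounds the probability of the whole event $\{\hat\tau(\gamma)\in U_b\}$ by $6\varepsilon+o(1)$.

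In Case 2, apply Lemma 9 with $k=\lceil\beta^\pm K\rceil$. It remains to treat environments with $\mathcal N\ge\frac\varepsilon{12}e^{kH}$. Let $\Lambda_c$ be the fraction of the mass $m_c$ carried by paths whose forward marks sum to more than $K(x^\pm-\eta/2)$. Set $\Lambda_c=0$ if $c$ is not separated, and ignore cells with $m_c=0$.

Given $\omega$, the $\Lambda_c$ are independent and lie in $[0,1]$. For large $\ell$, each has mean at least $\frac12e^{-KH_1^\pm}$. Hence
$$\sum_c\min(1,e^{kD}m_c)\,\Lambda_c$$
has conditional mean at least $\frac\varepsilon{24}e^{kH-KH_1^\pm}$, and conditional variance at most its mean. This lower bound tends to infinity with $K$, because $\beta^\pm H>H_1^\pm$. By Chebyshev's inequality, the sum is at least $1$ with conditional probability at least $1-\varepsilon$. In that event $\sum_cm_c\Lambda_c\ge e^{-kD}$, and (T2) gives
$$\Delta\ge K(x^\pm-\eta/2)-kD-o(1)\ge K(\varphi^\pm-\eta).$$
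This proves (15).

**Step 4: conclusion.** The disjoint events $\{\hat\tau(\gamma)\in U_b,\ \Delta\ge K(\varphi_b^\pm-\eta)\}$ have probabilities within $8\varepsilon+o(1)$ of $p_b$, by (14) and (15). The complement of their union has probability at most $2\eta+o(1)$. Apply Lemma 7 to this complement with $M=\eta^{-1/2}$. For $K\ge1/\eta$ we obtain
$$\frac1K\mathbb E_n^\pm\Delta\ge\sum_bp_b\varphi_b^\pm-C\sqrt\eta-CQ\big((\nu_0-\eta^{-1/2})_+\big)-o(1),$$
where $C$ does not depend on $\eta$. Add the two inequalities, and use (13) and (11):
$$\kappa/2\le C\sqrt\eta+CQ\big((\nu_0-\eta^{-1/2})_+\big).$$
Since $Q(\nu_0)=\lambda<\infty$, the right side tends to $0$ with $\eta$. This contradicts $\kappa>0$. ∎

## 7. Proof of Theorem 2

By irreducibility we may start the MERW at $0$. Its jump chain, obtained by deleting the steps along loops, follows a path $\gamma$ from $x$ to $y$ with probability $W(\gamma)\psi(y)/\psi(x)$. In particular, the walk visits $x$ with probability at most $g(0,x)\psi(x)$. The equation for $\psi$ also gives $\psi(y)\le\psi(x)/q$ for neighbours $x,y$.

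**(a)** We use the averaging method of Damron and Hanson [10]. Take $v\in F_h$, so that $h=\nabla\alpha(v)$. Let $z_n$ be independent of $\omega$ and uniform in a lattice cube of side $\varepsilon_nn$ centred at $nv$, where $\varepsilon_n\to0$ slowly. The function
$$\psi_n(x)=g(x,z_n)/g(0,z_n)$$
solves the equation for $\psi$ away from $z_n$, and $\log\psi_n$ is uniformly Lipschitz. The average defining $\mathbb E\log\psi_n(e_i)$ telescopes in direction $e_i$. By (2) and differentiability at $v$, it tends to $h\cdot e_i$.

Let $(\omega,\psi)$ be a subsequential limit in law. Then $A\psi=\rho\psi$, and the increments of $\log\psi$ are bounded and stationary with mean $h$. By the ergodic theorem for cocycles [18], a.s.
$$\log\psi(x)=\tilde h\cdot x+o(|x|)$$
for a random vector $\tilde h$ with mean $h$. The probability of visiting $x$ is exactly $g(0,x)\psi(x)/g(x,x)$, and it is at most $1$. With (2) and Lemma 2(b), this gives $\tilde h\cdot x\le\alpha(x)$ for all $x$. Since $\mathbb E\,\tilde h\cdot v=\alpha(v)$, the vector $\tilde h$ is a.s. a subgradient at $v$. By Theorem 1, $\tilde h=h$.

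This MERW visits $x$ with probability at most $\exp(h\cdot x-\alpha(x)+o(|x|))$. It is transient, since $g(0,0)<\infty$. By Borel–Cantelli, its limit directions lie in $F_h$. By Choquet's theorem, $\psi$ is a mixture of extremal solutions, and the law of the walk is the corresponding mixture of laws. So some extremal MERW also has all its limit directions in $F_h$.

**(b)** The set of pairs $(\omega,h)$ admitting a solution with $\log\psi(x)=h\cdot x+o(|x|)$ is analytic, hence universally measurable. By (a) and Fubini's theorem, almost every $\omega$ admits such a solution for almost every $h\in S^*$, with respect to surface measure. Each gives an extremal MERW directed into $F_h$. The faces are disjoint, so these walks are distinct. A set of full surface measure has the cardinality of the continuum.

**(c)** By Lemma 2 and Borel–Cantelli, almost every $\omega$ has the following properties for all large $n$:

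- $\mathcal W_n(0)\le e^{-c_0n}$;
- $\sum_{m\ge\log^2n}\mathcal W_m(x)\le n^{-2}$ for all $|x|\le n$;
- the bounds of Lemma 2(b) hold.

Fix such an $\omega$ and an arbitrary $\psi$.

The probability that the jump chain at some time has range $n$ and is within distance $cn$ of the origin is at most $e^{-c_0n}q^{-cn}$. For small $c$ this is summable. So its distance from the origin is eventually at least $c$ times its range.

Next we show that the range grows linearly. Let $x_1,x_2,\dots$ be the successive new sites of the jump chain, found at times $T_1<T_2<\cdots$. Fix $n$ and put $b=\lceil\log^2n\rceil$. For $i\le n$, let $L_i$ be the number of visits to $x_i$ before time $T_{i+b}$. A later visit to $x_i$ would complete a closed path of range greater than $b$, which has probability at most $n^{-2}$. Hence $T_n\le\sum_{i\le n}L_i$ with probability at least $1-1/n$.

Given the past at time $T_i$, the variable $L_i$ has mean at most $g(x_i,x_i)$ and second moment at most $C\log^2n$. These conditional means sum to at most $Cn$. After subtracting them, the variables are orthogonal whenever their indices differ by at least $b$. Chebyshev's inequality shows that $T_n>Cn$ has probability at most $Cn^{-1}\log^4n$. Borel–Cantelli along powers of $2$ gives $\limsup T_n/n\le C$.

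The MERW jumps with probability at least $2d/\rho$ at every step. Combining these facts gives $\liminf|X_n|/n\ge c$, with $c$ independent of $\omega$ and $\psi$.

Finally, the entropy sum telescopes:
$$-\sum_{i<n}\log\frac{P(X_i,X_{i+1})}{A(X_i,X_{i+1})}=n\log\rho-\log\psi(X_n).$$
By (2), the bound $g(0,x)\psi(x)$ is summable over the sites with $\log\psi(x)<\alpha(x)/2$. Only finitely many of these sites are visited. Hence $\log\psi(X_n)\ge\alpha(X_n)/2\ge cn$ for all large $n$, after decreasing $c$. ∎
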